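\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\vac}{{\bf 1}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\ve}{\varepsilon}
\newcommand{\CC}{{\cal C}}
\newcommand{\EE}{{\cal E}}
\newcommand{\II}{{\cal I}}
\newcommand{\TT}{{\cal T}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
{\Large\bf Super orbifold theory without finiteness conditions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

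\begin{abstract}
Let $V$ be a vertex superalgebra and $G$ a finite group of automorphisms of $V$. With no further hypothesis, each irreducible weak $V^G$-module is shown to embed in an irreducible weak $g$-twisted $V$-module for some $g\in G$. When $V$ is simple, the category of all weak $V^G$-modules is equivalent to the category of $G$-equivariant twisted $V$-modules. For an arbitrary simple vertex operator superalgebra this classifies the irreducible weak, admissible and ordinary $V^G$-modules, and shows that $V^G$ is rational exactly when $V$ is $g$-rational for all $g\in G$.
\end{abstract}

\section{Introduction}

This paper studies the modules for the fixed point subalgebra $V^G$ of a vertex superalgebra $V$ under a finite group $G$. Any $g$-twisted $V$-module with $g\in G$ restricts to a $V^G$-module. A conjecture going back to \cite{DVVV} predicts that, under suitable conditions on $V$, all irreducible $V^G$-modules are found inside irreducible twisted modules. We show that no conditions are needed.

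For vertex operator algebras the conjecture was proved in \cite{DRX} under the assumption that $V^G$ is regular. Dong, Ren and Yang \cite{DRY1} proved it for a simple, selfdual vertex operator superalgebra of CFT type. They assume that $G$ contains the canonical automorphism $\sigma$, that $V^G$ is regular, and that the irreducible twisted modules other than $V$ have positive conformal weight. Both proofs rest on modular invariance. McRae \cite{Mc} removed semisimplicity: he identified $V^G$-modules with equivariant twisted modules inside any suitable vertex tensor category of $V^G$-modules that contains $V$. Recently Riesen \cite{R} showed that $C_2$-cofiniteness and strong rationality pass to $V^G$ for every finite group, extending the solvable case \cite{Mi,CM}; see also \cite{SY}. McRae's theorem therefore applies to all simple $C_2$-cofinite vertex operator algebras of CFT type \cite[Theorem 1.5]{R}. Outside the tensor category setting the known results concern particular families. For instance, Tanabe treated finite dimensional modules over differential fields \cite{T1}, and weak modules for $V_L^+$ with $L$ a nondegenerate even lattice \cite{T3}.

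Our main result, Theorem \ref{main}, says that {\em for every vertex superalgebra $V$ and every finite automorphism group $G$, each irreducible weak $V^G$-module is a submodule of an irreducible weak $g$-twisted $V$-module for some $g\in G$.} Here $V$ need not be simple, conformal, finitely generated, rational or $C_2$-cofinite, the module need not be graded, and $G$ need not contain $\sigma$. Thus the theorem covers all finite orbifolds of Heisenberg algebras, of lattice algebras of any signature, and of affine and $W$-superalgebras at any level.

If $V$ is simple we can treat reducible modules as well. Taking $G$-invariants is then an equivalence from equivariant twisted weak $V$-modules to weak $V^G$-modules. In fact Theorem \ref{equiv} gives a necessary and sufficient condition on $(V,G)$ for this equivalence. For a simple vertex operator superalgebra the equivalence respects admissible and ordinary modules. So the classification in \cite[Section 5]{DRY1} holds with simplicity as its only hypothesis (Theorem \ref{class}). We also find that $V^G$ is rational if and only if $V$ is $g$-rational for all $g\in G$ (Theorem \ref{rat}). This reduces to cyclic groups the question whether rationality passes to $V^G$ in the absence of $C_2$-cofiniteness. We do not settle the cyclic case of that question.

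The idea is to build a twisted module from a $V^G$-module $M$ through its correlation functions. The invariant part of a product of fields of $V$ acts on $M$ as long as the insertion points are infinitesimally close to each other. We have to show that this formal germ is a series in roots of the insertion points. Rotating a $G$-invariant cluster of insertions gives differential equations for the germ, and auxiliary insertions provide enough invariant clusters. The closest earlier argument is Riesen's \cite{R}. He uses translations of invariant clusters, auxiliary insertions and the Nullstellensatz to bound derivatives in a relative $C_2$-quotient of $V$, and our Lemma \ref{cover} is a variant of his averaging and support lemmas. In his setting the equations have fixed order. For a weak module their order depends on the Taylor coefficient considered, and may a priori grow at any rate. The main new step, Theorem \ref{tame}, overcomes this by proving first that the growth is sublinear and then that it is bounded. Non-simple algebras are handled with the inertia group of a prime ideal.

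Section 2 fixes the notions of module and carries out the reduction to a prime ideal. Section 3 introduces the correlation functions, and Section 4 bounds their poles and proves that they are series in roots of the variables. The main theorem is proved in Section 5. Section 6 contains the equivalence of categories and the classification, and Section 7 treats rationality and regularity.

\section{Basics}

Throughout, $V=V_{\bar0}\oplus V_{\bar1}$ is a vertex superalgebra over $\C$ \cite{K}, with $Y(v,z)=\sum_n v_nz^{-n-1}$ and $Dv=v_{-2}\vac$. A finite group $G$ acts on $V$ by parity preserving automorphisms. The action is not assumed to be faithful. We set
$$U=V^G,\qquad q=|G|,\qquad N=q!,\qquad \pi=\frac1q\sum_{g\in G}g .$$
Until weights appear in Section 6, the words homogeneous and graded refer to parity. Modules are not required to have a parity grading.

For a vector space $X$, let $X((z_1^{1/N},\dots,z_n^{1/N}))$ be the space of series whose exponents lie in $\frac1N\Z$ and are bounded below. The substitution $z_1=z_2+x$ sends $z_1^s$ to $\sum_{k\ge0}\binom sk z_2^{s-k}x^k$.

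\begin{de}
An {\em $N$-module} is a vector space $W$ with a linear map $Y_W:V\to\Hom(W,W((z^{1/N})))$ such that $Y_W(\vac,z)={\rm id}$ and, for homogeneous $a,b\in V$ and all large $K$,
\begin{align}
(z_1-z_2)^KY_W(a,z_1)Y_W(b,z_2)&=(-1)^{\tilde a\tilde b}(z_1-z_2)^KY_W(b,z_2)Y_W(a,z_1),\label{loc}\\
x^KY_W(Y(a,x)b,z_2)&=\big((z_1-z_2)^KY_W(a,z_1)Y_W(b,z_2)\big)\big|_{z_1=z_2+x}.\label{ass}
\end{align}
Here $\tilde a$ is the parity of $a$.
\end{de}

This is a version of the $(V,T)$-modules of \cite{T2}. Let $\tau$ be the operator $z^s\mapsto e^{2\pi\sqrt{-1}s}z^s$. For $g\in G$, a weak $g$-twisted $V$-module in the sense of \cite{DRY1} is the same as an $N$-module satisfying
\begin{equation}\label{tw}
\tau Y_W(v,z)=Y_W(gv,z)\qquad(v\in V).
\end{equation}
This is the equivalence of the twisted Jacobi identity with weak commutativity and modified weak associativity; see \cite{DoLM} and \cite[Theorem 5.1]{Do}. The argument needs no grading. The Jacobi identity implies \eqref{loc}. Given \eqref{loc} and \eqref{tw}, let $ga=e^{-2\pi\sqrt{-1}s}a$ and denote either side of \eqref{loc} by $\Gamma(z_1,z_2)$. Then $x^K$ times the left side of the Jacobi identity is
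$$z_2^{-1}\delta\Big(\frac{z_1-x}{z_2}\Big)\Gamma(z_1,z_2)=z_2^{-1}\Big(\frac{z_1-x}{z_2}\Big)^{-s}\delta\Big(\frac{z_1-x}{z_2}\Big)\Gamma(z_2+x,z_2),$$
so the Jacobi identity amounts to \eqref{ass}.

We often use the following {\em cancellation principle}. Multiplication by $z_i-z_j$ is injective on $X((z_1^{1/N}))\cdots((z_n^{1/N}))$. The substitution $z_1=z_2+x$ is injective on $X((z_1^{1/N},z_2^{1/N}))$, since the series $(1+x)^s$ are linearly independent. Applying this to quotients of $X$ shows that neither operation changes the span of the coefficients of a series.

For subspaces $A\subset V$ and $X\subset W$, let $A\cdot X$ be the span of all $a_rw$ with $a\in A$ and $w\in X$. By cancellation,
\begin{equation}\label{prod}
A\cdot(B\cdot X)=B\cdot(A\cdot X)=(A\cdot B)\cdot X
\end{equation}
for graded $A,B\subset V$. In particular $V\cdot X$ is the submodule generated by $X$. If $A$ is $D$-stable then $A\cdot\vac=A$, so the product of graded $D$-stable subspaces of $V$ is commutative and associative. An {\em ideal} is a graded $D$-stable subspace $I$ with $V\cdot I\subset I$. We call $V\neq0$ {\em simple} if its only ideals are $0$ and $V$.

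\begin{de}
(1) The action of $G$ is {\em free} if $V\cdot(1-g)V=V$ for all $g\ne1$.

(2) For a subgroup $H$ of $G$, let $\mathfrak c_H$ be the set of $c\in V$ such that $Y(hv-v,x)c=0$ for all $h\in H$ and $v\in V$. It is graded and $D$-stable. Define the ideal
$$\mathfrak d_H=V\cdot\mathfrak c_H\cdot\prod_{g\in G\setminus H}(1-g)V^H .$$
A weak $U$-module $M$ has {\em type $H$} if $m\in\pi(\mathfrak d_H^{\,q+1})\cdot m$ for every $m\in M$.
\end{de}

A faithful action on a simple vertex superalgebra is free.

\begin{lem}\label{type}
(1) If the action is free, every weak $U$-module has type $\{1\}$.

(2) Let $M$ be an irreducible weak $U$-module. There are a $G$-stable ideal $I$ with $I^G\cdot M=0$ and a subgroup $H$ such that $M$ has type $H$ as a module for $(V/I)^G=U/I^G$.
\end{lem}

\begin{proof}
(1) In this case $\mathfrak d_{\{1\}}=V$.

(2) Let $P$ be the ideal of $U$ spanned by the homogeneous $u$ with $Y_M(u,z)=0$. Let $A\not\subset P$ be an ideal of $U$. By \eqref{prod}, $\{m\mid A\cdot m=0\}$ is a proper submodule and each $A\cdot m$ is a submodule. Hence
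\begin{equation}\label{gen}
A\cdot m=M\qquad(0\ne m\in M).
\end{equation}
It follows that $P$ is prime: a product of two ideals not contained in $P$ is not contained in $P$.

By Zorn's lemma choose an ideal $Q$ of $V$ maximal subject to $Q\cap U\subset P$. If $A\not\subset Q$ is an ideal of $V$, then $(A+Q)\cap U\not\subset P$. Since $P$ is prime, so is $Q$. In particular, a finite intersection of ideals not contained in $Q$ is not contained in $Q$. Put $I=\bigcap_g gQ$. Then $I^G\subset P$, and passing to $V/I$ we may assume $I=0$.

Let $G_Q$ be the stabilizer of $Q$, and let $H$ be the kernel of its action on $V/Q$. Put $\mathfrak a=\bigcap_{g\notin G_Q}gQ$, with $\mathfrak a=V$ if $G_Q=G$. This ideal is $G_Q$-stable, and
$$\mathfrak a\not\subset Q,\qquad \mathfrak a\cap Q=0,\qquad g\mathfrak a\subset Q\quad(g\notin G_Q).$$
Since $(h-1)V\subset Q$ for $h\in H$, we get $\mathfrak a\subset\mathfrak c_H\cap V^H$.

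Next, $(1-g)V^H\not\subset Q$ for $g\notin H$. If $g\notin G_Q$, apply $1-g$ to an element of $\mathfrak a\setminus Q$. If $g\in G_Q\setminus H$, use $V=V^H+Q$ and the fact that $g$ is nontrivial on $V/Q$. Hence $\mathfrak d_H\not\subset Q$, and the $G_Q$-stable ideal
$$A=\mathfrak a\cap\bigcap_{g\in G_Q}g(\mathfrak d_H^{\,q+1})$$
is not contained in $Q$.

Choose $u\in U\setminus P$ and $a\in A$ with $u-a\in Q$. After averaging we may assume that $G_Q$ fixes $a$. Then $q\pi(a)-|G_Q|u\in Q\cap U\subset P$, so $\pi(a)\notin P$. Now apply \eqref{gen} to the ideal $\pi(\mathfrak d_H^{\,q+1})$ of $U$.
\end{proof}

\section{Correlation functions and related results}

In this section and the next, $M$ is a weak $U$-module of type $H$.

A {\em frame} on a finite ordered set of positions, usually $[n]=\{1,\dots,n\}$, consists of finite dimensional graded $G$-stable subspaces $E_i\subset V$ and even integers $K_{ij}=K_{ji}\ge0$ with $x^{K_{ij}}Y(E_i,x)E_j\subset V[[x]]$ for $i\neq j$. Put $\Pi(x)=\prod_{i<j}(x_i-x_j)^{K_{ij}}$ and $E_S=\bigotimes_{i\in S}E_i$. Let $\Inv_S\subset E_{[n]}$ be the space of tensors fixed by the diagonal action of $G$ on the positions in $S$. For indexed quantities $\xi_i$, $\partial_i$ or $\nu_i$ we write $\xi_S$, $\partial_S$ or $\nu_S$ for their sum over $i\in S$.

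Define a linear map $F$ on $E_{[n]}$ by
$$F(v_1\otimes\cdots\otimes v_n;x)=\Pi(x)Y(v_1,x_1)\cdots Y(v_n,x_n)\vac\in V[[x_1,\dots,x_n]].$$
By locality, permuting the entries together with the variables changes $F$ only by the Koszul sign. Also $DF=\sum_i\partial_{x_i}F$. Put $z_i=e^{\zeta_i}\in\C[[\zeta_i]]$ and $\partial_i=\partial/\partial\zeta_i$. The {\em correlation function} of $t\in E_{[n]}$ is
$$\Phi(t;y)=Y_M\big(\pi F(t;y(z_1-1),\dots,y(z_n-1)),y\big)=\sum_{d\in\Z}\Phi_d(t)y^d .$$
One should think of the insertions as placed at $yz_1,\dots,yz_n$. For $m\in M$ we have $\Phi(t;y)m\in M((y))[[\zeta]]$ and $\Phi_d(t)m\in M[[\zeta]]$. The {\em order} of a series in $M[[\zeta]]$ is the least total degree of a monomial occurring in it.

We have $\Phi(t;y)=\Phi(\pi t;y)$, and $\Phi(u;y)=Y_M(u,yz_1)$ for $u\in U$. The $D$-derivative property gives
\begin{equation}\label{euler}
\partial_{[n]}\Phi_d(t)=d\,\Phi_d(t).
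\end{equation}
The passage from $F$ to $\Phi$ makes sense for any series in $V[[x]]$. It transforms multiplication, differentiation and specialization as follows:
\begin{equation}\label{dict}
x_i-x_j\ \mapsto\ y(z_i-z_j),\qquad \partial_{x_i}\ \mapsto\ y^{-1}\partial_{z_i},\qquad (x_i=x_j)\ \mapsto\ (\zeta_i=\zeta_j).
\end{equation}
In particular, enlarging the frame only multiplies $\Phi$ by factors $y(z_i-z_j)$.

Fix $m\in M$. Let $L_S(j)$ be the least integer $L\ge0$ such that, for all $\bu\in E_S$ and $|\alpha|\le j$, the coefficient of $\zeta^\alpha$ in $\Phi(\bu;y)m$ lies in $y^{-L}M[[y]]$. Here $|\alpha|=\sum\alpha_i$. The function $L_S$ is finite and nondecreasing, and it depends only on $m$ and the restriction of the frame to $S$.

\begin{lem}\label{fact}
Let $S$ be an initial segment of $[n]$ with complement $S'$, and let $\Pi_\times$ be the product of the factors of $\Pi$ joining $S$ to $S'$. Let $t=\bu\otimes\bv$ with $\bu\in E_S$ and $\bv\in E_{S'}$, at least one of which is $G$-invariant. Write
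$$\Pi_\times(y_1z_S,y_2z_{S'})\,\Phi(\bu;y_1)\Phi(\bv;y_2)m=\sum_{k,l\in\Z}B_{k,l}\,y_1^ky_2^l,$$
where $z_S$ and $z_{S'}$ are the two lists of variables. Then

(1) $\partial_SB_{k,l}=kB_{k,l}$.

(2) If $\zeta_S^\alpha\zeta_{S'}^\beta$ occurs in $B_{k,l}$, then $k\ge-L_S(|\alpha|)$ and $l\ge-L_{S'}(|\beta|)$.

(3) $\Phi_d(t)m=\sum_kB_{k,d-k}$, each monomial occurring in finitely many terms.

\noindent For any subset $S$ and any $t\in\Inv_S$ there is also a family $B_{k,l}$ satisfying (1)--(3).
\end{lem}

\begin{proof}
We may take $\bu,\bv$ homogeneous. Part (1) follows from \eqref{euler}.

Consider the product of the fields of $\bu$, multiplied by the factors of $\Pi$ internal to $S$, and substitute $x_i=x+s_i$. The coefficients are fields local with all $Y(v,x)$, and the value on $\vac$ is $e^{xD}F(\bu;s_S)$. By the uniqueness theorem \cite[Theorem 4.4]{K} the result is $Y(F(\bu;s_S),x)$. Apply it to $F(\bv;s_{S'})$, multiply by $\Pi_\times$ and apply $\pi$. As one tensor is invariant, we obtain
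\begin{equation}\label{cluster}
\pi F(t;x+s_S,s_{S'})=\Pi_\times(x+s_S,s_{S'})\,Y(\pi F(\bu;s_S),x)\,\pi F(\bv;s_{S'}).
\end{equation}
The coefficient of a monomial in $s$ on the right is a finite sum $\sum_if_i(x)Y(a^i,x)b^i$ with $f_i\in\C[x]$ and $a^i,b^i\in U$. By the left side it has no pole in $x$.

Multiply the Jacobi identity for $a^i,b^i$ on $M$ by $f_i(x)$ and sum over $i$. The residue in $x$ shows that $\sum_if_i(y_1-y_2)Y_M(a^i,y_1)Y_M(b^i,y_2)m$ is unchanged, up to the Koszul sign, when the two operators are interchanged. So it lies in $M((y_1,y_2))$. The same identity then shows that its value at $y_1=y_2+x$ is $Y_M(\sum_if_i(x)Y(a^i,x)b^i,y_2)m$.

Now substitute $s_i=y_1(z_i-1)$ for $i\in S$ and $s_i=y_2(z_i-1)$ for $i\in S'$. The bound on $l$ in (2) is clear from the definition of $B_{k,l}$, and the bound on $k$ follows by interchanging the operators. Putting $x=0$ gives (3). The last assertion follows by linearity and permutation of the positions.
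\end{proof}

Let $\kappa=\deg\Pi_\times$, and expand $\Pi_\times(y_1z_S,y_2z_{S'})^{-1}=y_1^{-\kappa}\sum_{i\ge0}p_i(z)(y_2/y_1)^i$ with Laurent polynomials $p_i$. For $t=\bu\otimes\bv$ as in the lemma this gives
\begin{equation}\label{inverse}
\Phi_k(\bu)\Phi_l(\bv)m=\sum_{i\ge0}p_i(z)B_{k+\kappa+i,\,l-i}.
\end{equation}

We turn to the auxiliary insertions. A {\em block} is a tensor
$$\delta=c\otimes\bigotimes_{g\in G\setminus H}(b_g-gb_g)$$
with homogeneous $c\in\mathfrak c_H$ and $b_g\in V^H$. Frames are always chosen so that the space attached to $b_g-gb_g$ contains $b_g$. An {\em auxiliary tensor} is $\ve=a\otimes\delta_1\otimes\cdots\otimes\delta_{q+1}$, where $a\in V$ is homogeneous and the $\delta_i$ are blocks. A tensor $\bv\otimes\ve$ with $\bv$ arbitrary is called {\em full}.

By \eqref{prod} and cancellation, the coefficients of the series $F(\ve;x)$ span $\mathfrak d_H^{\,q+1}$, whichever frames are used. Since $M$ has type $H$,
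\begin{equation}\label{unit}
\text{each $m\in M$ is a linear combination of coefficients of series $\Phi(\ve;y)m$.}
\end{equation}
Moving two entries to the last two positions also shows that
\begin{equation}\label{null}
F(t)=0\ \text{ if $t$ has an entry $hv-v$ with $h\in H$ and another entry in $\mathfrak c_H$.}
\end{equation}

A {\em cover} of $t\in E_{[n]}$ is a collection $\CC$ of nonempty proper subsets of $[n]$ such that $F(t)=\sum_{S\in\CC}F(t_S)$ for some $t_S\in\Inv_S$. The proof of (1) below uses the identity from the Fogarty--Benson proof of Noether's bound \cite{F}. Part (1), and part (2) for $H=\{1\}$, appear in \cite[Section 4]{R}, along with a form of (3) for $H=\{1\}$ and $\Lambda=0$.

\begin{lem}\label{cover}
(1) Let $S_g$ $(g\in G)$ be disjoint nonempty subsets of $[n]$ whose union is not $[n]$. The sets $S_I=\bigcup_{g\in I}S_g$ with $\emptyset\ne I\subset G$ cover every tensor.

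(2) Suppose that $t$ has a block as a tensor factor. Let $T$ be the set of positions of the differences $b_g-gb_g$ in this block, and let $i$ be a position outside the block. The sets $\{i\}\cup S$ with $S\subset T$ cover $t$.

(3) Let $t$ be full, let $\Lambda$ be $0$ or $\Z$, and let $\xi\in\C^n$. If every cover of $t$ has a member $S$ with $\xi_S\in\Lambda$, then $N\xi_i\in\Lambda$ for all $i$.
\end{lem}

\begin{proof}
(1) Let $\rho_S$ be the action of $G$ on the positions in $S$. For each $h\in G$ the product $\prod_g(\rho_{S_g}(hg)-1)$ has a zero factor. Expanding and summing over $h$ gives
$$\sum_{I\subset G}(-1)^{|I|}\Big(\sum_h\rho_{S_I}(h)\Big)\prod_{g\in I}\rho_{S_g}(g)=0.$$
The term $I=\emptyset$ is $q$ times the identity, and any other term has image in $\Inv_{S_I}$.

(2) We may assume that $t$ is a pure tensor with entry $v$ at $i$. Omitting the other entries, we have
$$\sum_{h\in G}hv\otimes c\otimes\bigotimes_{g\notin H}(hb_g-gb_g)=\sum_{h\in H}hv\otimes\delta .$$
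By \eqref{null}, $F$ sends the right side to $|H|F(t)$. Expand the left side by choosing $hb_g$ at the positions in $S\subset T$ and $-gb_g$ at the others. The term indexed by $S$ lies in $\Inv_{\{i\}\cup S}$.

(3) Choose $q$ blocks not containing the position $i$, and index them by $G$. By (2), the block indexed by $g$ has a set $S_g$ of positions of differences with $\xi_i+\xi_{S_g}\in\Lambda$. If some $S_g$ is empty we are done. Otherwise (1) gives a nonempty $I$ with $\sum_{g\in I}\xi_{S_g}\in\Lambda$. Then $|I|\xi_i\in\Lambda$, and $|I|$ divides $N$.
\end{proof}

\section{Poles and exponents}

We first show that the pole in $y$ is bounded uniformly over all Taylor coefficients.

\begin{thm}\label{tame}
For every frame and every $m\in M$, the functions $L_S$ are bounded. Equivalently, $\Phi_d(t)m=0$ for $d\ll0$.
\end{thm}

\begin{proof}
Fix $m$, and choose finitely many auxiliary tensors $\ve_r$ which suffice in \eqref{unit}. By \eqref{dict} the assertion for a given $t$ does not depend on the frame. So we use a single space $E$ at all positions and a single integer $K$ for all pairs, large enough for $t$ and all $\ve_r$. Write $L_n=L_{[n]}$ and $\ell=\max(L_1,\dots,L_q)$. Let $n_0$ be $q$ plus the length of an auxiliary tensor. Below, $C$ denotes constants independent of $j$.

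{\em Step 1: reduction to $\ell$.} For all $n\ge1$,
\begin{equation}\label{noether}
L_n(j)\le\max\{\ell(j_1)+\cdots+\ell(j_n)\mid j_1+\cdots+j_n\le j\}\le n\ell(j).
\end{equation}
This is clear for $n\le q$. For $n>q$, every tensor has a cover by Lemma \ref{cover}(1) applied to singletons. Lemma \ref{fact} then gives $L_n(j)\le\max(L_p(j')+L_{n-p}(j''))$, the maximum being over $0<p<n$ and $j'+j''\le j$. Induction proves \eqref{noether}. It remains to bound $\ell$.

{\em Step 2: extremal poles are seen by full tensors.} We claim that whenever $\ell(j)>0$, there are a full tensor $t$ of length at most $n_0$ and an integer $d$ with
\begin{equation}\label{insert}
\Phi_d(t)m\ne0,\qquad d\le-\ell(j)+C,\qquad J\le j+C,
\end{equation}
where $J$ is the order of $\Phi_d(t)m$.

Choose an invariant tensor $\bu$ of length at most $q$ and $|\alpha|\le j$ such that $\zeta^\alpha$ occurs in $\Phi_{-\ell(j)}(\bu)m$. By \eqref{unit}, $\zeta_S^\alpha\zeta_{S'}^\beta$ occurs in $\Phi_{-\ell(j)}(\bu)\Phi_l(\ve_r)m$ for some triple $(r,l,\beta)$ from a finite list independent of $j$. Here $S,S'$ are the positions of $\bu,\ve_r$. Put $t=\bu\otimes\ve_r$ and $d=-\ell(j)+l+\kappa$. By \eqref{inverse}, some $B_{k,d-k}$ contains a monomial $\zeta^\gamma$ dividing $\zeta_S^\alpha\zeta_{S'}^\beta$.

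For each $k$ let $m_k$ be the coefficient of $\zeta^\gamma$ in $B_{k,d-k}$. By Lemma \ref{fact}(2), $m_k=0$ unless
$$-\ell(j)\le k\le d+L_{S'}(|\beta|).$$
This interval has length at most $C$. By the Vandermonde determinant, $\sum_kk^im_k\ne0$ for some $0\le i\le C$. This vector is the coefficient of $\zeta^\gamma$ in $\partial_S^i\Phi_d(t)m$, which proves \eqref{insert}.

{\em Step 3: a degree bound.} For a cover $\CC$ of a full tensor $t$ put $R_\CC(\xi)=\prod_{S\in\CC}\xi_S$. By Lemma \ref{cover}(3) the only common zero of these polynomials is $0$. So the ideal they generate contains all monomials of some degree $e_0$. If there are $s$ covers, the ideal generated by the powers $R_\CC^a$ contains all monomials of degree $e_0sa$. Only finitely many sets of polynomials arise for lengths at most $n_0$. Hence there is one integer $e\ge2$ with the following property, for all such $t$, all $a\ge0$ and all nonzero homogeneous $f\in M[\zeta]$:
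\begin{equation}\label{nss}
R_\CC(\partial)^af=0\ \text{ for every cover $\CC$ of $t$}\quad\Longrightarrow\quad\deg f<ea .
\end{equation}

{\em Step 4: $\ell(j)=o(j)$.} Take $t,d,J$ as in \eqref{insert}, and let $f$ be the component of degree $J$ of $\Phi_d(t)m$. Put $a=\lfloor J/e\rfloor$. By \eqref{nss}, $R_\CC(\partial)^af\ne0$ for some cover $\CC$. So for some $S\in\CC$ the series
$$\partial_S^a\Phi_d(t_S)m=\sum_kk^aB_{k,d-k}$$
contains a monomial of degree $J-a$. Lemma \ref{fact}(2) gives $-d\le L_S(j')+L_{S'}(j'')$ with $j'+j''=J-a$. Together with \eqref{noether} and \eqref{insert} this yields
\begin{equation}\label{rec}
\ell(j)\le C+\max\Big\{\sum_{i=1}^{n_0}\ell(j_i)\ \Big|\ \sum_{i=1}^{n_0}j_i\le(1-1/e)j+C\Big\}.
\end{equation}
The inequality is trivial when $\ell(j)=0$, so it holds for all $j$.

Choose $\theta$ with $1-1/e<\theta<1$, and then $0<\eta<1$ with $\lambda=n_0^{1-\eta}\theta^\eta<1$. There is $j_0$ such that for $j\ge j_0$ the constraint in \eqref{rec} implies $\sum_i(j_i+1)\le\theta(j+1)$. Then all $j_i<j$, and $\sum_i(j_i+1)^\eta\le\lambda(j+1)^\eta$ by concavity. If $C_0\ge\max(\ell(j_0),C/(1-\lambda))$, induction on $j$ gives $\ell(j)\le C_0(j+1)^\eta$.

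{\em Step 5: $\ell$ is bounded.} Let $t$ be any full tensor of length at most $n_0$, and let $d\le0$ with $\Phi_d(t)m\ne0$. Let $J$ be the order of this series and $f$ its lowest component. Put
$$b=n_0\ell(J),\qquad a=2b+1,\qquad p(X)=\prod_{k=-b}^b(X-k).$$
Let $\CC$ be a cover of $t$ and $S\in\CC$. In the decomposition of $\Phi_d(t_S)m$, the term $B_{k,d-k}$ has order greater than $J$ unless $-b\le k\le d+b$. Since $d\le0$, the operator $p(\partial_S)$ kills the terms in this range. So $p(\partial_S)\Phi_d(t_S)m$ has order greater than $J$.

It follows that $\prod_{S\in\CC}p(\partial_S)\,\Phi_d(t)m$ has no component of degree $J-a|\CC|$. But that component is $R_\CC(\partial)^af$. As this holds for every cover, \eqref{nss} gives
$$J<e\,(2n_0\ell(J)+1).$$
By Step 4, $J$ is bounded independently of $t$ and $d$. Then so is $-d\le n_0\ell(J)$. By \eqref{insert}, $\ell$ is bounded.
\end{proof}

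We identify $z_i^s$ with $e^{s\zeta_i}$.

\begin{thm}\label{alg}
(1) Each $\Phi_d(t)m$ lies in $M[z_1^{\pm1/N},\dots,z_n^{\pm1/N}]$ and is homogeneous of degree $d$ in the $z_i$.

(2) Given a homogeneous $v\in V$ and $m\in M$, there is a constant $C(v,m)$ such that the variable attached to $v$ has exponents at least $-C(v,m)$ in $\Phi_d(v\otimes\bv)m$, for all tensors $\bv$, all frames and all $d$.
\end{thm}

\begin{proof}
By Theorem \ref{tame}, the sums in Lemma \ref{fact}(3) and \eqref{inverse} are finite. This has two consequences.

(a) If $t\in\Inv_S$, then $\Phi_d(t)m$ is killed by $p(\partial_S)$ for some polynomial $p$ with simple integer roots.

(b) If $\bu$ is invariant with positions $S$, then $\Phi_k(\bu)\Phi_l(\ve)m$ is obtained from finitely many $\Phi_d(\bu\otimes\ve)m$ by applying polynomials in $\partial_S$, multiplying by Laurent polynomials in $z$, and adding.

(1) Let ${\cal O}=\C[\zeta_i,z_i^{\pm1/N}]$, in the relevant variables. First let $t$ be full. By (a) there is a polynomial $p$ with integer roots such that $\prod_{S\in\CC}p(\partial_S)$ kills $\Phi_d(t)m$ for every cover $\CC$. By Lemma \ref{cover}(3), the common zeros of the polynomials $\prod_{S\in\CC}p(\xi_S)$ lie in $(\frac1N\Z)^n$. They form a countable algebraic set, hence a finite one. By the Nullstellensatz there is a nonzero polynomial $p'$ with roots in $\frac1N\Z$ such that every $p'(\partial_i)$ kills $\Phi_d(t)m$. So $\Phi_d(t)m\in M\otimes{\cal O}$.

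For arbitrary $t$, apply (b) with $\bu=\pi t$, take Taylor coefficients in the variables of $\ve$, and use \eqref{unit}. This shows that $\Phi_d(t)m\in M\otimes{\cal O}$ for all $t$.

It remains to exclude logarithms. Let $\nu_i$ be the derivation of ${\cal O}$ with $\nu_i\zeta_j=\delta_{ij}$ and $\nu_iz_j^{1/N}=0$. Write $[t]=\Phi_d(t)m$. As $\nu_S$ is the nilpotent part of $\partial_S$, (a) gives $\nu_S[t]=0$ for $t\in\Inv_S$.

Let $t=v\otimes\bv\otimes\ve$, with $v$ in position $0$. Let $T$ be the set of positions of the differences in the first two blocks, and write $b_i-g_ib_i$ for the entry at $i\in T$. Each element of $G\setminus H$ occurs twice among the $g_i$. For $S\subset T$, let $t(v',h,S)$ be obtained from $t$ by placing $v'$ at $0$, $hb_i$ at $i\in S$ and $-g_ib_i$ at $i\in T\setminus S$. Then
$$(\nu_0+\nu_S)\sum_{h\in G}[t(hv,h,S)]=0,\qquad \nu_S\sum_{h\in G}[t(v,h,S)]=0 .$$
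Subtract and sum over $S$. As in Lemma \ref{cover}(2), $\sum_{h,S}[t(hv,h,S)]=|H|[t]$. Thus
$$|H|\,\nu_0[t]+\sum_{i\in T}\nu_i\sum_{h\in G}\ \sum_{S\ni i}[t(hv-v,h,S)]=0 .$$
The terms with $h\in H$ vanish by \eqref{null}. For $h\notin H$ choose $i'\ne i$ with $g_{i'}=h$. The sum over $S\ni i$ then has the entry $hb_{i'}-g_{i'}b_{i'}=0$. Hence $\nu_0[t]=0$.

By symmetry, $\Phi_d(\bu\otimes\ve)m$ contains no logarithm of a variable of $\bu$. Using (b) and \eqref{unit} once more proves that $\Phi_d(t)m$ is a Laurent polynomial for all $t$. It is homogeneous by \eqref{euler}.

(2) From now on write $\Phi(t)m=\sum_d\Phi_d(t)m$, a formal series in the $z_i^{\pm1/N}$. Put $v$ in position $0$. Multiplication by $z_i-z_j$ does not change the least exponent of $z_0$ in a Laurent polynomial, so we may choose the frames.

By \eqref{unit} it suffices to treat, in place of $m$, the coefficient $m'$ of a monomial $z_A^\gamma$ in some $\Phi(\ve)m$. Here $A$ is the set of positions of $\ve$. Fix the frame on $\{0\}\cup A$ independently of $\bv$, and let $C_1$ bound all $L_S$ with $S\subset\{0\}\cup A$. By Lemma \ref{fact},
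$$Z:=\Phi(\pi(v\otimes\bv)\otimes\ve)m=\Pi_\times\,\Phi(v\otimes\bv)\Phi(\ve)m .$$
By Lemmas \ref{fact} and \ref{cover}(2), each monomial $z^\xi$ of $Z$ satisfies $\xi_A\ge-C_1$, and $\xi_0+\xi_S\ge-C_1$ for some $S\subset A$.

Now $\Phi(v\otimes\bv)m'$ is the coefficient of $z_A^\gamma$ in $\Pi_\times^{-1}Z$, where $\Pi_\times^{-1}$ is expanded in nonnegative powers of $z_A$. A monomial $z^\xi$ contributes only if $\xi_i\le\gamma_i$ for all $i\in A$. With $C_2=\sum_{i\in A}|\gamma_i|$ this gives $\xi_0\ge-C_1-C_2$. The matching term of $\Pi_\times^{-1}$ has degree at most $C_1+C_2$ in $z_A$. So its exponent of $z_0$ is at least $-\sum_{i\in A}K_{0i}-C_1-C_2$. Neither bound depends on $\bv$.
\end{proof}

\section{Irreducible modules for $V^G$}

By Theorem \ref{alg}, $\Phi(t)m\in M((z_1^{1/N},\dots,z_n^{1/N}))$. We reconstruct a module from these series, in the spirit of Zhu's construction of modules from correlation functions \cite{Z}. For an $N$-module $W$ put $Y_W(v_1\otimes\cdots\otimes v_n;z)=Y_W(v_1,z_1)\cdots Y_W(v_n,z_n)$. An action of $G$ on $W$ is {\em compatible} if $gY_W(v,z)=Y_W(gv,z)g$.

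\begin{prop}\label{ind}
Let $M$ be a weak $U$-module of type $H$. There is an $N$-module $W$ with a compatible action of $G$ such that

(1) $W^G=M$ as $U$-modules, and $W=V\cdot M$;

(2) for $t\in\Inv_S$, every monomial $z^\xi$ of $Y_W(t;z)$ has $\xi_S\in\Z$.
\end{prop}

\begin{proof}
Let $\TT$ be the tensor algebra on symbols $v(r)$, linear in $v\in V$, with $r\in\frac1N\Z$. Put $v(z)=\sum_rv(r)z^{-r-1}$. Define $\Theta:\TT\otimes M\to M$ by $\Theta(m)=m$ and
$$\Theta\big(v_1(z_1)\cdots v_n(z_n)m\big)=\Pi(z)^{-1}\Phi(v_1\otimes\cdots\otimes v_n)m,$$
where $(z_i-z_j)^{-1}$ is expanded in nonnegative powers of $z_j$ for $i<j$. By \eqref{dict} this does not depend on the frame. Let $W$ be the quotient of $\TT\otimes M$ by the $\TT$-submodule $\{w\mid\Theta(\TT w)=0\}$, and let $Y_W(v,z)$ be the action of $v(z)$. Then $M$ embeds in $W$. An identity holds in $W$ exactly when it holds after multiplying on the left by an arbitrary product of fields and applying $\Theta$. We check the axioms in this way.

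{\em Truncation.} Multiply $\Pi(z)v_1(z_1)\cdots v_n(z_n)m$ on the left by further fields and apply $\Theta$. The denominators that remain involve only nonnegative powers of $z_1,\dots,z_n$. By Theorem \ref{alg}(2), the exponents of $z_1,\dots,z_n$ are bounded below independently of the further fields. So the series lies in $W((z_1^{1/N},\dots,z_n^{1/N}))$. Its product with $\Pi(z)^{-1}$ is $v_1(z_1)\cdots v_n(z_n)m$, as one sees by the same test. Hence the latter lies in $W((z_1^{1/N}))\cdots((z_n^{1/N}))$. Taking coefficients in $z_2,\dots,z_n$ shows that $Y_W(v_1,z_1)w\in W((z_1^{1/N}))$ for all $w$.

{\em Vacuum and locality.} An entry $\vac$, with the corresponding $K_{ij}$ equal to $0$, does not change $F$. So $Y_W(\vac,z)={\rm id}$. The symmetry of $F$ gives \eqref{loc}.

{\em Associativity.} Write $x^KY(a,x)b=\sum_{k\ge0}c^kx^k$ with $K$ large and even. Then \eqref{ass} says that
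\begin{equation}\label{taylor}
Y_W(c^k,z_2)=\frac1{k!}\partial_{z_1}^k\big((z_1-z_2)^KY_W(a,z_1)Y_W(b,z_2)\big)\big|_{z_1=z_2}.
\end{equation}
This holds in $V$. Give the labels $1,2$ to the positions of $a,b$ and take $K_{12}=K$. For all tensors $\bu,\bv$ we get
$$\Pi^{-1}F(\bu\otimes c^k\otimes\bv)=\frac1{k!}\partial_{x_1}^k\big((x_1-x_2)^K\,\Pi^{-1}F(\bu\otimes a\otimes b\otimes\bv)\big)\big|_{x_1=x_2},$$
each side with its own $\Pi$. After clearing denominators this identity involves only the operations in \eqref{dict}. It therefore holds for $\Phi$. The positions $1,2$ are adjacent, so expanding the denominators commutes with differentiation and with setting $z_1=z_2$. This proves \eqref{taylor} on $W$.

For $u\in U$, Lemma \ref{fact} gives $\Phi(\bv\otimes u)m=\Pi_\times\Phi(\bv)Y_M(u,z)m$. So $Y_W(u,z)m=Y_M(u,z)m$. Let $G$ act naturally on $\TT$ and trivially on $M$. Since $\Theta$ is invariant, this induces a compatible action on $W$. By \eqref{prod}, $W=V\cdot M$. Also $\pi(v_rm)=(\pi v)_rm\in M$, which proves (1). Part (2) follows from Lemma \ref{fact}(1) and (3), because the expansion of $\Pi^{-1}$ has integral exponents.
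\end{proof}

\begin{lem}\label{dedekind}
Let $W$ be an $N$-module with property (2) of Proposition \ref{ind}. Let $H'$ be a subgroup of $G$ such that $Y_W(hv,z)=Y_W(v,z)$ for all $h\in H'$ and $v\in V$. Then for all $v_g,b_g\in V$, with the factors in any fixed order,
$$\prod_{g\in G}\big(\tau Y_W(v_g,z_g)-Y_W(gv_g,z_g)\big)\prod_{g\notin H'}Y_W(b_g-gb_g,z'_g)=0 .$$
\end{lem}

\begin{proof}
For $i=0,1$ set
$$\Sigma_i=\sum_{h\in G}\ \prod_{g\in G}\big(\tau^iY_W(hv_g,z_g)-Y_W(gv_g,z_g)\big)\prod_{g\notin H'}\big(\tau^iY_W(hb_g,z'_g)-\tau Y_W(gb_g,z'_g)\big).$$
Expand according to the set $S$ of factors in which the first summand is chosen. The sum over $h$ produces a tensor in $\Inv_S$. By hypothesis, applying $\tau$ to all variables in $S$ does not change this term. So $\Sigma_0=\Sigma_1$.

In $\Sigma_0$ every summand has a zero factor, at $g=h$. In $\Sigma_1$ the same holds for $h\notin H'$, and the summands with $h\in H'$ are all equal. So the summand $h=1$ of $\Sigma_1$ is zero. Apply $\tau^{-1}$ to each variable $z'_g$.
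\end{proof}

\begin{thm}\label{main}
Let $V$ be any vertex superalgebra and $G$ any finite group of automorphisms of $V$. Every irreducible weak $V^G$-module is isomorphic to a $V^G$-submodule of an irreducible weak $g$-twisted $V$-module for some $g\in G$.
\end{thm}

\begin{proof}
Let $M$ be an irreducible weak $U$-module. Twisted modules for a quotient of $V$ by a $G$-stable ideal are twisted $V$-modules. So by Lemma \ref{type}(2) we may assume that $M$ has type $H$. The $N$-module $W$ of Proposition \ref{ind} is generated by any nonzero vector of $M$. Hence it has a maximal proper submodule, and this meets $M$ in $0$. The quotient $X$ is an irreducible $N$-module which contains $M$ and has property (2) of Proposition \ref{ind}.

Let $H'$ be the subgroup of all $h$ with $Y_X(hv,z)=Y_X(v,z)$ for all $v$. Suppose that \eqref{tw} fails on $X$ for every $g\in G$. We can then choose homogeneous $v_g,b_g$ so that each factor in Lemma \ref{dedekind} is a nonzero field on $X$. Each such field $A(z)$ is local with all $Y_X(v,z)$, because $\tau$ commutes with multiplication by polynomials. By cancellation, $\{w\mid A(z)w=0\}$ is a proper submodule, so it is $0$. The product of these fields is therefore nonzero, contradicting Lemma \ref{dedekind}. So $X$ is $g$-twisted for some $g$.
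\end{proof}

\begin{rem}
For general $V$, a reducible $U$-module need not embed in any sum of twisted modules. Let $V=\C[a,Da,D^2a,\dots]$ be the free commutative vertex algebra, and let $G=\{\pm1\}$ act by $a\mapsto\pm a$. The quadratic part of $U$ is a free $\C[D]$-module on the elements $u^j=aD^{2j}a$, $j\ge0$. So $M=\C[\epsilon]/(\epsilon^2)$ is a $U$-module with $Y_M(u^j,z)=\epsilon z^{-j^2}$, on which monomials of degree at least $4$ act as zero. In an $N$-module, \eqref{ass} forces the pole order of $Y_W(u^j,z)w$ to grow at most linearly in $j$.
\end{rem}

\section{Equivariant twisted modules}

Let $\EE(V,G)$ be the following category. An object is a direct sum $W=\bigoplus_{g\in G}W_g$ of weak $g$-twisted $V$-modules $W_g$, with a compatible action of $G$ such that $hW_g=W_{hgh^{-1}}$. Morphisms preserve the decomposition and commute with $V$ and $G$.

Suppose that $X$ is a weak $g$-twisted module with a compatible action of a subgroup $G'\subset C_G(g)$. Then the induced space $\C[G]\otimes_{\C[G']}X$ is an object, with $Y(v,z)(h\otimes w)=h\otimes Y_X(h^{-1}v,z)w$. Its invariants form a $U$-module isomorphic to $X^{G'}$.

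The next lemma is the analogue of the existence of Galois coordinates for commutative rings \cite{CHR}.

\begin{lem}\label{galois}
If the action is free, there are finitely many homogeneous $a^i,b^i\in V$ and $n_i\in\Z$ with $\sum_ia^i_{n_i}(hb^i)=\delta_{h,1}\vac$ for all $h\in G$.
\end{lem}

\begin{proof}
The functions $G\to V$ form a vertex superalgebra under pointwise operations. The constant functions form a subalgebra $A$, and the functions $h\mapsto hb$ form a subalgebra $B$. By \eqref{prod}, $A\cdot B$ is a subalgebra containing both. For $g\ne1$ write $\vac=\sum a_n(b-gb)$, a finite sum. The function $h\mapsto\sum a_n(hb-gb)$ lies in $A\cdot B$, takes the value $\vac$ at $1$, and vanishes at $g$. An iterated $(-1)$-product of these functions over all $g\neq1$ is $h\mapsto\delta_{h,1}\vac$.
\end{proof}

Let $W\in\EE(V,G)$, take $K$ large, and put $k_i=K-n_i-1\geq0$ and
$$\Gamma_i=q(z_1-z_2)^KY_W(a^i,z_1)\,\pi\,Y_W(b^i,z_2)=\sum_{h\in G}(z_1-z_2)^KY_W(a^i,z_1)Y_W(hb^i,z_2)h .$$
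Let $\Gamma_i(s)$ be the coefficient of $z_1^sz_2^{k_i-s}$ in $\Gamma_i$. Substitute $z_1=z_2+x$ and take the coefficient of $x^{k_i}z_2^0$. Then \eqref{ass} and Lemma \ref{galois} give
\begin{equation}\label{resolution}
w=\sum_i\sum_{s\in\frac1N\Z}\binom s{k_i}\Gamma_i(s)w\qquad(w\in W).
\end{equation}
The sum is finite for each $w$.

For a submodule $X$ of an $N$-module $W$, let $\II_gX$ be the span of the coefficients of all $(\tau Y_W(v,z)-Y_W(gv,z))w$ with $v\in V$ and $w\in X$. Let $W[g]$ be the set of vectors killed by all these fields. By locality and cancellation, $\II_gX$ and $W[g]$ are submodules, and the operations $\II_g$ commute. Note that $W[g]$ is the largest $g$-twisted submodule of $W$.

\begin{lem}\label{crt}
Assume that the action is free. If $W$ is an $N$-module with $\prod_{g\in G}\II_gW=0$, then $W=\bigoplus_gW[g]$. This applies to the modules in Proposition \ref{ind}, and to all submodules of objects of $\EE(V,G)$.
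\end{lem}

\begin{proof}
By freeness and \eqref{prod}, $(1-g)V\cdot X=X$ for every submodule $X$ and $g\ne1$. Hence $\II_gX+\II_hX=X$ for $g\ne h$. So $W=\prod(\II_g+\II_h)W$, the product being over all pairs of distinct elements. Each term of the expansion involves all but at most one of the $\II_g$, and so lies in some $W[g]$.

Let $X=W[g]\cap\sum_{h\ne g}W[h]$. Then $\II_gX=0$, so $\II_hX=X$ for all $h\ne g$. But $\prod_{h\ne g}\II_hX=0$. Thus $X=0$ and the sum is direct.

The hypothesis is clear for submodules of sums of twisted modules. For the modules in Proposition \ref{ind} it follows from Lemma \ref{dedekind} with $H'=\{1\}$, since $(1-g)V\cdot W=W$.
\end{proof}

\begin{thm}\label{equiv}
The functor $W\mapsto W^G$ from $\EE(V,G)$ to the category of all weak $V^G$-modules is an equivalence if and only if the action is free. In particular, it is an equivalence for every finite automorphism group of a simple vertex superalgebra.
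\end{thm}

\begin{proof}
Assume that the action is free. The functor is essentially surjective by Lemma \ref{type}(1), Proposition \ref{ind} and Lemma \ref{crt}. It is exact, and $W^G=0$ implies $W=0$ by \eqref{resolution}. So it is faithful and reflects isomorphisms.

Let $f:W^G\to (W')^G$ be a $U$-homomorphism with graph $X$. By Lemma \ref{crt}, $V\cdot X$ is a subobject of $W\oplus W'$, and its invariants are $U\cdot X=X$. The projection $V\cdot X\to W$ is bijective on invariants, hence an isomorphism. So $V\cdot X$ is the graph of a morphism extending $f$, and the functor is full.

Conversely, suppose that $X=V/(V\cdot(1-g)V)$ is nonzero for some $g\ne1$. It is an untwisted module with $Y_X(gv,z)=Y_X(v,z)$. A nontrivial character of $\langle g\rangle$ therefore defines a compatible action on $X$. The induced object is nonzero and has no nonzero invariants.
\end{proof}

Now let $V$ be a vertex operator superalgebra, so that $V$ is $\frac12\Z$-graded by weight and $G$ fixes the conformal vector. We use admissible and ordinary twisted modules as in \cite{DRY1}. A weak twisted module is admissible exactly when it has a $\frac1{2N}\Z$-grading, bounded below, in which $v_r$ has degree $\wt v-r-1$. Indeed, one recovers the grading of \cite{DRY1} by splitting into cosets and shifting. It is ordinary when $L(0)$ is semisimple with finite dimensional eigenspaces and the eigenvalues in each coset of $\frac1{2N}\Z$ are bounded below.

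\begin{prop}\label{graded}
Let $G$ act freely on a vertex operator superalgebra $V$, and let $W\in\EE(V,G)$. If $W^G$ is admissible (resp.\ ordinary), then so is each $W_g$.
\end{prop}

\begin{proof}
By Theorem \ref{equiv} we may take $W$ to be the module built from $M=W^G$ in Proposition \ref{ind}. Suppose that $M$ is admissible. The operator $\Phi_d(v_1\otimes\cdots\otimes v_n)$ has degree $\sum_i\wt v_i+d-\deg\Pi$. So $\Theta$ preserves degrees when $v(r)$ is given degree $\wt v-r-1$, and $W$ inherits a grading. If $M$ is ordinary, then $L(0)$ is semisimple on $W=V\cdot M$, and we treat each coset of $\frac1{2N}\Z$ separately.

In both cases we may thus assume that $W$ has a $G$-stable $\frac1{2N}\Z$-grading $W=\bigoplus_n W(n)$, with $W^G$ in nonnegative degrees. Each $W_g=W[g]$ is a graded submodule. We must show that the grading is bounded below, and that the $W(n)$ are finite dimensional if the $W(n)^G$ are.

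Choose the $a^i,b^i$ of Lemma \ref{galois} to have definite weights, all at most $\Delta$. Let $E$ be the span of their $G$-orbits, and take $K$ so that \eqref{loc} holds on $E$. For $0\ne w\in W(n)$, let $\mu(w)$ be the least exponent occurring in the series $Y_W(a,z)w$ with $a\in E$. It is finite by \eqref{resolution}, and $\mu(hw)=\mu(w)$.

Suppose that $\Gamma_i(s)w\ne0$. The second formula for $\Gamma_i$ and locality give $s\ge\mu(w)$. The first formula gives $k_i-s\ge-n-\Delta$, since $W^G$ lies in nonnegative degrees. With $C=\Delta+\max_ik_i$ we get
\begin{equation}\label{mu}
\mu(w)\le s\le n+C .
\end{equation}
By \eqref{resolution} such a pair $(i,s)$ exists. So $\mu(w)\le\deg w+C$ for every nonzero $w$ of definite degree.

Choose $b\in E$ of definite weight such that the coefficient $w'$ of $z^{\mu(w)}$ in $Y_W(b,z)w$ is nonzero. For $a\in E$, the coefficient of $z_2^{\mu(w)}$ in $(z_1-z_2)^KY_W(a,z_1)Y_W(b,z_2)w$ is $z_1^KY_W(a,z_1)w'$. By locality its exponents are at least $\mu(w)$. Therefore
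$$\mu(w)-K\le\mu(w')\le\deg w'+C\le n+\mu(w)+\Delta+C .$$
So $n\ge-K-\Delta-C$, and the grading is bounded below.

It follows that $\mu$ is bounded below on each $W(n)$. By \eqref{mu}, only finitely many $\Gamma_i(s)$ are nonzero on $W(n)$. Each is a finite linear combination of operators $a^i_r\,\pi\,b^i_{r'}$. In the ordinary case these have finite rank on $W(n)$, so $\dim W(n)<\infty$ by \eqref{resolution}.
\end{proof}

We can now list the irreducible modules. Let $V$ be simple and of countable dimension, and let $G$ act faithfully. Irreducible modules then have countable dimension, so their endomorphisms are scalars by Dixmier's form of Schur's lemma.

Let ${\cal S}$ be the set of isomorphism classes of irreducible weak $g$-twisted $V$-modules, for all $g\in G$. The group $G$ acts on ${\cal S}$ by $Y_{X\circ h}(v,z)=Y_X(hv,z)$. The stabilizer $G_X$ acts projectively on $X$, with a $2$-cocycle $\alpha_X$. Let $\Omega_\lambda$ $(\lambda\in\Lambda_X)$ be the simple modules for the twisted group algebra $\C^{\alpha_X}[G_X]$, and write
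$$X=\bigoplus_{\lambda\in\Lambda_X}\Omega_\lambda\otimes X_\lambda,\qquad X_\lambda=\Hom_{\C^{\alpha_X}[G_X]}(\Omega_\lambda,X).$$
Irreducibility and inequivalence of the $X_\lambda$ were known in several settings \cite{DY,MT,DRY1,DRY2}. The main point below is that the list is complete.

\begin{thm}\label{class}
Let $V$ be a simple vertex superalgebra of countable dimension and $G$ a finite automorphism group.

(1) As $X$ runs over representatives of the $G$-orbits in ${\cal S}$ and $\lambda$ over $\Lambda_X$, the modules $X_\lambda$ are nonzero, irreducible and pairwise inequivalent. Every irreducible weak $V^G$-module is isomorphic to one of them.

(2) If $V$ is a vertex operator superalgebra, then $X_\lambda$ is admissible (resp.\ ordinary) if and only if $X$ is. So (1) also holds with weak replaced by admissible, or by ordinary, on both sides.
\end{thm}

\begin{proof}
(1) By Theorem \ref{equiv} it suffices to list the simple objects of $\EE(V,G)$, which is Clifford theory. A simple object $W$ is generated over $V$ by the $G$-orbit of one vector. So it has a maximal $V$-submodule $W'$, and $\bigcap_hhW'=0$. Hence $W$ is a finite direct sum of irreducible twisted modules, and $G$ permutes its isotypic components transitively.

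The $X$-isotypic component has the form $X\otimes\Omega^*$ for a $\C^{\alpha_X}[G_X]$-module $\Omega$, and $W\cong\C[G]\otimes_{\C[G_X]}(X\otimes\Omega^*)$. Conversely, the subobjects of such an induced object correspond to the submodules of $\Omega^*$. So it is simple exactly when $\Omega$ is. It determines the orbit of $X$, and once $X$ is fixed it determines $\Omega$. For $\Omega=\Omega_\lambda$ its invariants are $X_\lambda$.

(2) On an admissible module with no proper nonzero submodule compatible with the grading, $L(0)-\deg$ is a scalar by Schur's lemma. So every $L(0)$-stable subspace is compatible with the grading, and the module is irreducible as a weak module.

If $X$ is admissible or ordinary, then so is its $U$-submodule $X_\lambda$. If $X_\lambda$ is admissible or ordinary, then so is the corresponding object $W$, by Proposition \ref{graded}. Its grading is given by $L(0)$ up to a shift, so its submodule $X$ has the same property.
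\end{proof}

\section{Rationality and regularity}

A vertex operator superalgebra is {\em $g$-rational} if its admissible $g$-twisted modules are completely reducible. It is {\em $g$-regular} if every weak $g$-twisted module is a direct sum of irreducible ordinary ones. For $g=1$ one says rational and regular. For solvable $G$, the ``only if'' part of the rationality statement below is in \cite{DH}.

\begin{thm}\label{rat}
Let $V$ be a simple vertex operator superalgebra and $G$ a finite automorphism group. Then $V^G$ is rational (resp.\ regular) if and only if $V$ is $g$-rational (resp.\ $g$-regular) for every $g\in G$.
\end{thm}

\begin{proof}
An admissible module is completely reducible as an admissible module if and only if it is so as a weak module. One direction follows from the proof of Theorem \ref{class}(2). For the other, take the degree zero part of a projection onto an admissible submodule.

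Suppose that $V$ is $g$-rational for all $g$. Let $M=W^G$ be an admissible $U$-module with a submodule $M'$. By Proposition \ref{graded}, $W$ is completely reducible over $V$. Choose a $V$-linear projection of $W$ onto $V\cdot M'$, average it over $G$, and restrict it to invariants. This gives a $U$-linear projection of $M$ onto $M'$. So $U$ is rational.

Suppose that $U$ is rational, and let $X$ be an admissible $g$-twisted module. The object $W=\C[G]\otimes X$ has $W^G\cong X$, which is a completely reducible $U$-module. By Theorem \ref{equiv}, $W$ is a direct sum of simple objects. Each of these is completely reducible over $V$, by the proof of Theorem \ref{class}(1). Hence so is the submodule $X$ of $W$.

For regularity apply the same two arguments to weak modules. By Theorem \ref{class}, all irreducible weak $U$-modules are ordinary if and only if all members of ${\cal S}$ are.
\end{proof}

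\begin{coro}
Let $V$ and $G$ be as in Theorem \ref{rat}. The following are equivalent:

(1) $V^G$ is rational;

(2) $V^{G'}$ is rational for every subgroup $G'$ of $G$;

(3) $V^{\langle g\rangle}$ is rational for every $g\in G$.

\noindent The same holds with regular in place of rational.
\end{coro}

\begin{proof}
By Theorem \ref{rat}, each condition says that $V$ is $g$-rational (resp.\ $g$-regular) for all $g\in G$.
\end{proof}

Combined with the cyclic case \cite{CM}, the corollary gives another proof of Riesen's result \cite{R} that every finite orbifold of a strongly rational vertex operator algebra is regular.

\end{document}
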